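\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Fix}{Fix}
\title{Relative and real packing stability in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $M$ be a compact connected symplectic manifold of dimension at least four,
possibly with smooth boundary, and let $L$ be a closed Lagrangian in its
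interior. We prove that $M$ is fully packed by $k$ equal balls relative to $L$
for all large $k$. If $M$ is closed and $L$ is the fixed locus of an
anti-symplectic involution, the packings can be made real. The symplectic form
need not be rational. In particular, ordinary packing stability holds for all
these manifolds.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Packings by a few symplectic balls meet obstructions stronger than volume
\cite{MP}. Biran \cite{Bi1,Bi2} discovered that, in a closed four-manifold with
a rational symplectic class, these disappear once there are enough balls. This
\emph{packing stability} was extended to closed rational manifolds of every
dimension by Buse and Hind \cite{BH}, to all closed four-manifolds by Buse, Hind
and Opshtein \cite{BHO}, and to compact four-manifolds with smooth boundary by
Edtmair \cite{E1}. It can fail when the boundary is not smooth \cite{CGH,E1}.
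Two recent preprints determine the ball packings of a ball of dimension at least
six \cite{O1}, and the Seshadri constants of a polarized projective manifold at
many points \cite{O2}. To our knowledge, the conjecture that stability holds in
general \cite[Conjecture 13.2]{S2} has remained open above dimension four, both
for irrational forms and for general smooth boundaries.

Barraud and Cornea \cite{BaC} asked for packings whose balls meet a Lagrangian
exactly in their real parts. Additional obstructions then appear \cite{BiC}, and
Buhovsky \cite{Bu} showed that one of them is sharp. Rieser \cite{Ri} developed
the real blow-up and blow-down and obtained a stability theorem from them. His
theorem assumes that $M$ is a closed four-manifold, that it is not of
Seiberg--Witten simple type, that $[\omega]$ is a multiple of a rational class,
and that the Lagrangian is the fixed locus of a real structure. In this paper we
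remove all of these hypotheses for packings by equal balls.

Our method owes two ideas to Edtmair \cite{E1}. One cuts the region under the
graph of a Hamiltonian by factoring its time-one map, and one joins thin
ellipsoids by ribbons. We also use his smooth version \cite{E2} of Banyaga's
perfectness theorem \cite{Ba}. The main new step is to decompose the manifold
into subgraphs of compactly supported Hamiltonians, joined by ribbons, and to
send the errors of the factorizations along the ribbons to places where they can
be absorbed.

\subsection{Setting and Notation}

Throughout, $n=m+1\geq2$. We write points of $\C^n=\C\times\C^m$ as $(z_0,x)$,
with $z_0=t+is$ and $x=(z_1,\dots,z_m)$. The symplectic form is
$dt\wedge ds+\omega_0$. We put $\mu_i=\pi|z_i|^2$,
$\theta_i=\arg(z_i)/2\pi$, $r=\mu_1+\dots+\mu_m$, and
\[
E(b,a)=\{\mu_0/b+r/a\leq1\}.
\]

\begin{defn}
Let $L\subset M^{2n}$ be Lagrangian. A symplectic embedding
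$\psi:E(b,a)\to\Int M$ is \emph{relative} if $\psi^{-1}(L)=E(b,a)\cap\R^n$. If
$L=\Fix(\phi)$ for an anti-symplectic involution $\phi$, we call $\psi$
\emph{real} if $\phi(\psi(z))=\psi(\bar z)$. The numbers $p_k$, $p_{L,k}$ and
$p_{\R,k}$ are the suprema of the fraction of $\Vol M$ filled by $k$ disjoint
equal balls whose embeddings are, respectively, arbitrary, relative and real.
\end{defn}

\begin{defn}
A \emph{domain} is a compact subset $W$ of a symplectic $2n$-manifold, with
connected interior, which is a smooth codimension zero submanifold with boundary
except at finitely many points. At these points it is
$\{\sum_{j=0}^m\pm\operatorname{Im}z_j^2\geq0\}$ in a Darboux chart. A
\emph{port} is a Darboux chart, centered on $\partial W$, in which
$W=\{s\geq0\}$.
\end{defn}

\begin{rem}\label{rem:planar}
We will use some standard consequences of Moser's argument in the plane; compare
\cite[Section 3.1]{S1}. Let $U_1\subset\dots\subset U_l$ be connected open sets
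whose areas exceed $c_1<\dots<c_l$, respectively. Then the closed disc $D(c_l)$
of area $c_l$ has an area-preserving embedding which takes each $D(c_i)$ into
$U_i$. The same holds for upper half-discs and relatively open subsets of
$\{s\geq0\}$ containing $0$. In that case, for any small $\delta$, the embedding
may be taken to be $(\delta t,s/\delta)$ near the diameter. Finally, any two
symplectic embeddings of a closed disc in a connected open set are isotopic
through such embeddings.
\end{rem}

\subsection{Main Results}

\begin{thm}[Packing stability]\label{thm:balls}
Let $(M^{2n},\omega)$, $n\geq2$, be compact and connected, possibly with smooth
boundary. Let $L\subset\Int M$ be a non-empty closed Lagrangian.
\begin{enumerate}
\item For all sufficiently large $k$, we have $p_{L,k}=1$.
\item If $M$ is closed and $L=\Fix(\phi)$ for an anti-symplectic involution
$\phi$, then $p_{\R,k}=1$ for all sufficiently large $k$.
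\end{enumerate}
\end{thm}

This follows from a statement about a single ellipsoid.

\begin{thm}\label{thm:ellipsoid}
Let $M$ and $L$ be as above, and suppose that $\Vol E(b,a)=\Vol M$. If $b/a$ is
sufficiently large, then $\vartheta E(b,a)$ has a relative embedding in $M$ for
every $\vartheta<1$. In case (2) it has a real embedding.
\end{thm}

Taking $L$ to be a small torus, we obtain

\begin{cor}\label{cor:absolute}
Every compact connected symplectic manifold of dimension at least four, with
empty or smooth boundary, has $p_k=1$ for all large $k$. It is also fully filled
by a multiple of $E(b,1)$ for all large $b$.
\end{cor}

Theorem \ref{thm:balls} fails for $n=1$, since a circle may divide a surface into
unequal areas. Our threshold is not effective. Unlike \cite{Ri}, we do not treat
balls of different radii, or the packing numbers below the threshold.

In Section \ref{sec:applications} we cut $M$ in two along a hypersurface
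containing $L$ and apply the next result to the halves.

\begin{thm}[Filling]\label{thm:filling}
Let $W$ be a domain with a port. Let $E_a^+=E(b,a)\cap\{s\geq0\}$, where $b$ is
chosen so that $\Vol E_a^+=\Vol W$. Then every sufficiently small $a$ is
\emph{admissible} in the following sense. For each $\vartheta<1$ and all small
$\delta>0$, there is a symplectic embedding $\vartheta E_a^+\to W$ which takes
$\{s>0\}$ into $\Int W$ and which, near $\{s=0\}$, is $(\delta t,s/\delta,x)$ in
the port.
\end{thm}

\section{Networks and Their Deformations}

We fix a domain $W$ with a port until the end of Section \ref{sec:filling}.

\subsection{Networks}

A \emph{Hamiltonian} on a closed ball $X\subset\C^m$ is a function $H(t,x)$ with
compact support in $(0,1)\times\Int X$. Signs are chosen so that the
characteristics of $\{s=H\}$ trace out the flow $\Phi_H^t$, and we put
$\Phi_H=\Phi_H^1$. The concatenation $H*H'$ runs $H'$ first, so
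$\Phi_{H*H'}=\Phi_H\Phi_{H'}$. A function $A(x)$ stands for $\zeta(t)A(x)$, with
$\zeta\geq0$ of integral one. Such autonomous factors are allowed to be merely
continuous, but we only take flows of smooth Hamiltonians.

\begin{defn}
A \emph{network} $\cN$ is a locally finite graph without loops, with one edge
$o$, the \emph{root}, that has a free end. It carries the following data:
\begin{enumerate}
\item for each vertex $v$, a closed ball $X_v\subset\C^m$ and a Hamiltonian
$H_v\geq0$ on it;
\item for each edge $e$, a closed ball $O_e\subset\C^m$ centered at $0$;
\item for each endpoint $v$ of $e$, a symplectic \emph{attaching map}
$\iota_{e,v}:O_e\hookrightarrow\Int X_v$ and a time $t_{e,v}\in(-1,0)$, the
times at $v$ being distinct.
\end{enumerate}
The \emph{cell} of $v$ is $\{|t|\leq1,\ 0\leq s\leq H_v\}\subset\C\times X_v$.
We attach to it the sets
$\{t=t_{e,v},\,-1\leq s\leq0\}\times\iota_{e,v}(O_e)$. The two sets belonging
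to $e$, and their neighborhoods, are glued at $s=-1$ by the attaching maps and a
half-turn of the plane. They form the \emph{ribbon} of $e$. The union $|\cN|$ of
the cells and ribbons lies in a germ of a symplectic manifold, and its volume is
$\sum_v\int H_v$.

A finite network \emph{embeds} if a neighborhood of $|\cN|$ has a symplectic
embedding which, near the free end, is $(t-t_{o,v},s+1,x)$ in the port, and which
takes the rest of $|\cN|$ into $\Int W$.
\end{defn}

A \emph{chain} is a finite sequence of points $x_j\in X_{v_j}$ in which
consecutive points are the two images of an interior point of some $O_e$. We say
that its endpoints are \emph{linked}. A single point counts as a chain.

\begin{rem}\label{rem:reroute}
By the coisotropic neighborhood theorem, a neighborhood of a ribbon is standard
relative to its ends. Its length and its planar shape are therefore irrelevant.
This lets us reroute an embedded network in two ways.

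(a) If $H_v=A*H'$, we may give $A$ its own vertex, joined to $v$ by a ribbon
running just below the cell of $H'$. The cross-section of this ribbon is any ball
in $\Int X_v$.

(b) We may give every factor its own vertex, and replace the edges by thin ribbons
which follow given chains. These run along the old ribbons and just below the old
cells. They are embedded and disjoint if all of their cross-sections in each
$X_v$ are disjoint.
\end{rem}

\subsection{Moser Stability for Networks}

The next proof uses the familiar correspondence between positive Hamiltonians and
positively curved connections; compare \cite{Po}. Families are piecewise smooth
in their parameter $\sigma$, and may be reparametrized.

Orient the edges. Given $\Theta_e\in\Ham_c(\Int O_e)$, put
$\Theta_{e,v}=\iota_{e,v}\Theta_e^{\pm1}\iota_{e,v}^{-1}$, with opposite signs at
the two ends of $e$. Let $\Pi_v$ be the product of the $\Theta_{e,v}$ in order of
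decreasing $t_{e,v}$.

\begin{prop}\label{prop:moser}
Suppose that a finite network with smooth Hamiltonians embeds. Let
$H_v^\sigma\geq0$ and $\Theta_e^\sigma$ be families starting at $H_v$ and at the
identity, with $\Theta_o^\sigma=\mathrm{id}$ and
\begin{equation}\label{eq:holonomy}
\Phi_{H_v^\sigma}\,\Pi_v^\sigma=\Phi_{H_v}.
\end{equation}
Then the network with Hamiltonians $H_v^1$ embeds, once each $\iota_{e,v}$ is
composed with a suitable initial segment of the product $\Pi_v^1$.
\end{prop}

\begin{proof}
Let $Q_v=\{|t|<1+\epsilon,\ |s|<\epsilon\}$, and let $\chi(s)$ increase from $0$
to $1$ on $[\epsilon/3,2\epsilon/3]$. Enlarge all the balls slightly to open ones.
The substitution $s\mapsto s+\chi H_v$ identifies a neighborhood of the cell with
$Q_v\times X_v$, carrying the form $\Omega(H_v)+dt\wedge ds$, where
\[
\Omega(H)=\omega_0+dt\wedge d(\chi H).
\]
Adding thin bands times the $O_e$, with the root band stopping at $\partial W$,
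we obtain an open set $Z\subset\Int W$. It is homotopy equivalent to a graph, so
$H^2_c(Z;\R)\cong H_{2n-2}(Z;\R)=0$.

Generate $\Theta_e^\sigma$ by a Hamiltonian $G_e^\sigma(t,x)$ with $G_e^0=0$.
Here $t$ runs across the band, and the support lies to one side of its center
line. On the band we take the form $\omega_0+dt\wedge dG_e^\sigma$. Over a collar
of $\partial Q_v$ we add the same terms to $\Omega(H_v)$. The result is a flat
connection over the collar, with holonomy $\Phi_{H_v}(\Pi_v^\sigma)^{-1}$ at the
lower right corner. By \eqref{eq:holonomy}, this is also the holonomy of
$\Omega(H_v^\sigma)$.

Parallel transport therefore gives maps $u_p^\sigma\in\Ham_c(X_v)$, for $p$ in
the collar, such that $(p,x)\mapsto(p,u_p^\sigma x)$ takes the first connection to
the second. It identifies the closed two-forms as well, since their difference is
pulled back from the base and vanishes near $\partial X_v$. As
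$u^0_p=\mathrm{id}$, we may extend $u^\sigma$ over $Q_v$ by cutting off $\sigma$.
We use the extension to pull back $\Omega(H_v^\sigma)$.

Now add $dt\wedge ds$ everywhere. Since $\chi'H_v^\sigma\geq0$, we obtain
symplectic forms on $Z$, and they are independent of $\sigma$ outside a compact
set. Moser's argument \cite{MS} relates them by a compactly supported isotopy. At
$\sigma=1$, the coordinates given by $u^1$ exhibit the cell of $H_v^1$. Along the
center line of a band, $u^1$ is the product of those $\Theta^1_{e,v}$ which occur
at later times. This gives the stated attaching maps.
\end{proof}

We write $H\succeq H'$ if, in every embedded network, a factor $H$ of a
Hamiltonian may be replaced by $H'$ with no other change. We have three rules.
\begin{enumerate}
\item[(R1)] If $H\geq H'\geq0$, then $H\succeq H'$.
\item[(R2)] In a given embedded network, a factor may be replaced by any
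sufficiently $C^0$-close non-negative one. In particular, a continuous factor may
be replaced by a slightly larger smooth one.
\item[(R3)] If $H$ and $H'$ are joined by non-negative Hamiltonians with a common
time-one map, then $H\succeq H'$.
\end{enumerate}
The first two follow from the definition, and the third is Proposition
\ref{prop:moser} with all $\Theta_e=\mathrm{id}$. Relations deduced from these
rules may be rescaled and used in any Darboux chart. By (R3), $A*A'$ and $A+A'$
are interchangeable when $A$ and $A'$ Poisson commute. Also, reparametrizing the
two factors of $\Phi_A^t\cdot(\Phi_A^t)^{-1}\Phi_H^t$ separately shows that
\begin{equation}\label{eq:split}
H\succeq A*\big((H-A)\circ\Phi_A^t\big)\qquad\text{if }0\leq A\leq H.
\end{equation}

\subsection{Commutators}

A \emph{commutator in} an open set $U$ will mean a family $[f^\sigma,g^\sigma]$,
where $[f,g]=fgf^{-1}g^{-1}$ and the entries are paths in $\Ham_c(U)$ starting at
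the identity. A family may be held constant at first, so one entry can be a fixed
element of $\Ham_c(U)$. The commutator is \emph{$\alpha$-fine} if the components
of $U$ have diameter less than $\alpha$. Commutators in disjoint sets multiply to
a single commutator.

\begin{thm}[Edtmair {\cite[Corollary 1.6]{E2}}]\label{thm:perfect}
There is an integer $N_0=N_0(m)$ with the following property. Let $X^{2m}$ be a
connected open symplectic manifold and let $U\Subset X$ be open. On a
$C^\infty$-neighborhood of the identity in the kernel of the Calabi homomorphism
of $\Ham_c(U)$, there is a map $\psi\mapsto(f_j,g_j)\in\Ham_c(X)^{2N_0}$ with
$\psi=\prod_j[f_j,g_j]$, which takes smooth families to smooth families.
\end{thm}

We combine this with Banyaga's fragmentation argument.

\begin{lem}\label{lem:fine}
There is an integer $N_1=N_1(m)$ with the following property. Let $X^{2m}$ be a
connected open subset of a product of planes and flat cylinders, let $C\subset X$
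be compact, and let $\alpha>0$. Suppose that the functions $G_\sigma$ are
supported in $C$, have mean zero, and are sufficiently $C^\infty$-small, uniformly
in $\sigma$. Then their flow is a product of $N_1$ $\alpha$-fine commutators in
$X$, which depend smoothly on any parameters.
\end{lem}

\begin{proof}
Cover a connected compact set containing $C$ by balls
$B_i\Subset B_i'\Subset X$ of diameter less than $\alpha$, centered on a fine
lattice. We may arrange that the $B_i'$ fall into $l=l(m)$ families of disjoint
balls. Using a partition of unity, and then transferring integrals between
overlapping balls, split $G$ linearly into functions of mean zero supported in the
$B_i$.

Let $G^j$ be the sum over the $j$th family, and let $\Psi_j$ be the flow of
$G^1+\dots+G^j$. Then $\Psi_{j-1}^{-1}\Psi_j$ is generated by
$G^j\circ\Psi_{j-1}$. For small $G$, Theorem \ref{thm:perfect} applies to it in
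each $B_i'$ of that family. This gives $lN_0$ commutators in all, but their entries
need not start at the identity. Their initial product is the identity, so we may
append its inverse, and then contract the initial entries in both halves at once.
Thus $N_1=2lN_0$ suffices.
\end{proof}

The next lemma is a form of the classical displacement trick; see \cite{BIP}.

\begin{lem}\label{lem:absorb}
Let $J_1,\dots,J_{3N}\geq0$ have the same time-one map $R$. Let
$c=c_1\cdots c_N$, where $c_j$ is a commutator in $U_j$ and
$R(U_j)\cap U_j=\emptyset$. Then there are isotopies $\gamma_i$ such that
\[
(J_1\circ\gamma_1^{-1})*\dots*(J_{3N}\circ\gamma_{3N}^{-1})
\]
has time-one map $R^{3N}c$. Here $\gamma_i=R^{3N-i}w_iR^{i-3N}$, where $w_i$ is a
word of length at most two in the entries of one $c_j$.
\end{lem}

\begin{proof}
Put $D(w)=(R^{-1}wR)w^{-1}$. The time-one map in question is
$R^{3N}D(w_1)\cdots D(w_{3N})$. If $c_j=[f,g]$, then
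$D(f^{-1})D(g^{-1})D(gf)=c_j$, because maps supported in $U_j$ commute with maps
supported in $R^{-1}U_j$.
\end{proof}

\subsection{Transport of Errors}

We call $K_b=\max(b-r,0)$, and its positive multiples, \emph{cones} of
\emph{size} $b$. We write $K_b^q$ for the translate centered at $q$. Note that
$\int K_b=b^n/n!$. Fix a smooth $\nu\geq0$ of integral one with support in
$(1/2,1)$, and put
\[
S=\int K_b\,\nu(b)\,db.
\]

\begin{defn}
A \emph{bump} is a function which, in some Darboux chart, is
$\ell\,b\,S(x/\sqrt b)$, with $b$ rational and $0<\ell<1/4$. On its \emph{core}
$\{r\leq b/2\}$, its flow rotates by $\ell$ turns per unit time. Its \emph{active
set} is $\{r<b/2,\ \operatorname{Re}z_1>0\}$. A \emph{gate} is a vertex whose
Hamiltonian is a single bump.
\end{defn}

\begin{defn}
A network is \emph{periodic} if, outside a finite part, it consists of finitely
many disjoint \emph{ends} (possibly none), on each of which a shift $\Delta$ acts
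freely with finitely many orbits. The shift multiplies the coordinates $x$ by
$\sqrt\lambda$ and the Hamiltonians by $\lambda$, for a rational $\lambda<1$.
Other objects are called periodic if they are invariant under a power of $\Delta$
outside a finite part. We pass to such powers freely. Distances in the $j$th
period are measured after applying $\Delta^{-j}$.

The network is \emph{realized} if every finite subnetwork containing the root is
the member $\eta=0$ of a smooth family $\cN_\eta$ which embeds for small $\eta>0$.

A periodic set of gates $\cG$ \emph{covers} the network if there are periodic
closed balls $C_v\subset\Int X_v$ such that $H_v$ is supported in $\Int C_v$ and
every point of $C_v$ is linked to the active set of a gate in $\cG$. If $H_v=0$,
then $C_v$ may be empty.
\end{defn}

We call a Hamiltonian isotopy \emph{$\beta$-small} if it never moves a point
farther than $\beta$ from where it started.

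\begin{prop}\label{prop:correction}
Let $\cG$ cover a periodic network $\cN$, and let $N\in\N$. There is an integer
$P$ such that, for every $\beta>0$, some $\alpha>0$ has the following property.
Let $\cN_\eta$ realize a finite subnetwork, and let $H_v^\sigma\geq0$ start at the
Hamiltonians of $\cN_\eta$. Suppose that
\begin{enumerate}
\item $\Phi_{H_v^\sigma}^{-1}\Phi_{H_v^0}$ is a product of $N$ $\alpha$-fine
commutators in $\Int C_v$;
\item for $v\in\cG$, the function $H_v^\sigma$ is autonomous and rotates the core
at a speed within $\alpha$ of the speed $\ell$ of the gate.
\end{enumerate}
Then, for small $\eta>0$, the network with Hamiltonians $H_v^1$ embeds after the
following changes. The attaching maps are moved by $\beta$-small isotopies. For
$v\in\cG$, the function $H_v^1$ is replaced by $P$ factors
$P^{-1}H_v^1\circ\gamma_i^{-1}$ with $\beta$-small $\gamma_i$. The vertices within
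a bounded distance of the omitted part of $\cN$ are deleted.

The changes at a vertex follow a periodic rule, and depend smoothly on the data
within a bounded distance of it.
\end{prop}

\begin{proof}
By compactness, there are finitely many edge paths modulo $\Delta$, which we call
routes, and an $\epsilon>0$ with the following property. The $\epsilon$-ball about
any point of $C_v$ is carried along some route into a fixed compact subset of the
active set of a gate. At vertices whose routes leave the subnetwork we make no
deformation; these will be deleted.

A fine commutator is the product of its restrictions to the components of its open
set. Sort these components by route. Each gate is then the destination of at most
$N'$ commutators, where $N'$ is independent of $\alpha$. Put $P=12N'$. Split each
commutator into four more, according to $\lfloor2P\theta_1/\ell\rfloor\bmod4$,
evaluated at one point of the image of each component in the gate. For small
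$\alpha$, the image of each class has a neighborhood of fixed size which is
displaced by the time-one map of $P^{-1}H_v^\sigma$.

Start with all $\Theta_e=\mathrm{id}$, and consider the defects
\[
d_v=\Phi_{H_v^\sigma}^{-1}\,\Phi_{H_v^0}\,\Pi_v^{-1}.
\]
Suppose that a commutator $c$ is a factor of $d_v$, and that its route continues
along an edge $e$ to $v'$. Multiplying $\Theta_{e,v}$ by a suitable conjugate of
$c$ deletes this factor from $d_v$. It multiplies $d_{v'}$ by a conjugate of the
image of $c$ under $\iota_{e,v'}\iota_{e,v}^{-1}$. The conjugating maps are
subproducts of $d_v$, $\Pi_v$ and $\Pi_{v'}$.

We perform this operation simultaneously on all translates under a high power of
$\Delta$. A bounded number of rounds then brings every commutator to its gate. By
induction on the rounds, all entries and all conjugating maps tend uniformly to
the identity as $\alpha\to0$. Hence the supports stay arbitrarily close to their
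images along the routes. In particular, each operation takes place inside the
required $\iota_{e,v}(\Int O_e)$, and the final supports are still displaced.

Now $d_v=\mathrm{id}$ away from $\cG$, and at a gate $d_v$ is a product of $4N'$
displaced commutators, some perhaps trivial. Apply Lemma \ref{lem:absorb} with
$J_i=P^{-1}H_v^\sigma$. The resulting families satisfy \eqref{eq:holonomy}, and
Proposition \ref{prop:moser} completes the proof.
\end{proof}

\section{Local Models}

We first deform Hamiltonians to bumps, and bumps to sums of cones, with errors to
which Proposition \ref{prop:correction} applies. We then show how to merge cones.

\subsection{Approximation by Bumps and Cones}

\begin{lem}\label{lem:bumps}
Let $H\geq0$ be smooth, non-zero and supported in the interior of a ball $C$, and
let $\alpha>0$. There is a path $H^\sigma\geq0$ of constant integral, supported in
$\Int C$, from $H$ to a concatenation $H'$ of bumps, such that
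$\Phi_{H^\sigma}^{-1}\Phi_H$ is a product of $N_1$ $\alpha$-fine commutators in
$\Int C$. For a smooth family $H_\eta\geq0$ through $H$, supported in a compact
subset of $\Int C$, the same holds smoothly for small $\eta$, with $H'$ replaced
by a multiple $c_\eta H'$.
\end{lem}

\begin{proof}
The isotopy $\Phi_{H^\sigma}^{-1}\Phi_H$ is generated by
\[
G_\sigma=-\int_0^1\partial_\sigma H_t^\sigma\circ\Phi_{H^\sigma}^t\,dt,
\]
which has mean zero. By Lemma \ref{lem:fine}, it suffices to make $G_\sigma$
small.

Convolve $H$ in $x$ with a small normalized bump, and take a Riemann sum. After
normalizing the integral, we obtain a $C^\infty$-approximation
$\sum c_i(t)S_i(x)$, with $c_i\geq0$ and bumps $S_i$. We move to it linearly.
Next, move linearly to $\sum\tilde c_i(t)S_i$. Here the $\tilde c_i\geq0$ have
disjoint supports, are bounded independently of $l$, and have the same integrals
as the $c_i$ over each interval $[j/l,(j+1)/l]$. The primitives of
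$\tilde c_i-c_i$ are $O(1/l)$, so integration by parts gives $G_\sigma=O(1/l)$ in
every $C^k$-norm. Both steps apply to nearby Hamiltonians.
\end{proof}

Let $K_{b,\kappa}\geq K_b$ be obtained by convolving $K_b$, as a function of $r$,
with an even mollifier of width $\kappa$. For $1/h\in\N$, put
\[
S^h=h\sum_l\nu(lh)K_{lh},\qquad S^{h,\kappa}=h\sum_l\nu(lh)K_{lh,\kappa}.
\]
The point of the next lemma is its uniformity as $\kappa\to0$.

\begin{lem}\label{lem:kinks}
In each case below, choose the constant $c$ so that $G$ has mean zero.
\begin{enumerate}
\item There is an integer $N_2=N_2(m)$ with the following property. Given
$\alpha>0$, for small $h$ and all $\kappa\leq h^3$, the flow of
$\pm G$, where $G=cS^{h,\kappa}-S$, up to time one is a product of $N_2$
$\alpha$-fine commutators in $\{r<1\}$. Moreover, $c=1+O(h^3)$.
\item For small $\kappa$, the flow of $G=K_{1,\kappa}-cS$ over a bounded time
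interval is a product of commutators in $\{r<2\}$, whose number is independent of
$\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $F(r)=\int_0^1G(r\tau)\tau^{m-1}d\tau$. Then $F$ vanishes beyond the support
of $G$, and
\[
G=mF+rF'=\sum_i\partial_{\mu_i}(\mu_iF).
\]
Let $d=\kappa+\operatorname{dist}(r,\{h,2h,\dots\})$. In case (1) we claim that,
with $\epsilon=h$,
\begin{equation}\label{eq:bounds}
|F|\leq C\epsilon h^2,\qquad|F'|\leq C\epsilon h,\qquad
|F^{(k)}|\leq C_k\epsilon\,d^{2-k}\quad(k\geq2).
\end{equation}
A Riemann sum of mesh $h$ has error $O(h^k)$ for a compactly supported function
whose $(k-1)$st derivative has bounded variation. Apply this to
\[
b\mapsto\nu(b)\int_0^1\max(b-r\tau,0)\,\tau^{m-1}d\tau
\]
with $k=3$, and to its $r$-derivative with $k=2$. Smoothing contributes only
$O(\kappa)$. This gives the first two bounds and the estimate for $c$. In the same
way $G'=O(h)$, while $G^{(k)}=O(hd^{1-k})$ for $k\geq2$. The last bound follows
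from $G=mF+rF'$ when $r\geq1/3$. When $r\leq1/3$, the function $G$ is affine in $r$
with coefficients $O(h^3)$. This proves the claim.

At each node $lh$, cut off the first-order Taylor polynomial of $F$ at scale $h$.
Let $F_0$ be the sum of these functions, and let $F_1=F-F_0$. For all $k\geq0$,
\[
|F_0^{(k)}|\leq C_k\epsilon h^{2-k},\qquad|F_1^{(k)}|\leq C_k\epsilon d^{2-k}.
\]
On the orthant of the variables $\mu_i$, take a Whitney partition of unity
$\chi_Q$, subordinate to slightly enlarged dyadic cubes $Q$. Their side $\delta_Q$
is comparable to a small multiple of $h$ for $F_0$, and of $d$ for $F_1$. Then $G$
is the sum of the functions
\[
G_Q=\sum_i\partial_{\mu_i}(\mu_i\chi_QF_j),\qquad j=0,1.
\]
These have mean zero and Poisson commute. Their cubes fall into a bounded number of
families of disjoint cubes.

After dividing the symplectic form by $\delta_Q$, the part of $\C^m$ over $Q$ is
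one of finitely many products of discs and annuli. On this model, $G_Q/\delta_Q$
has support in a fixed compact set and is $O(\epsilon)$ in every $C^k$-norm. The
maps from the models to $\C^m$ are uniformly Lipschitz. Apply Lemma
\ref{lem:fine} in each model, and multiply the commutators within each family.
This proves (1).

In case (2), the bounds \eqref{eq:bounds} hold with $h=\epsilon=1$. The same
argument therefore applies to a fixed small multiple of $G$, and we take a power
of its flow.
\end{proof}

\subsection{Merging Cones}

Cutting a cone into sectors goes back to Traynor \cite{Tr} and Schlenk \cite{S1}.
The part left over has arbitrarily small volume, but its flow still permutes the
sectors. We use this before discarding it.

\begin{lem}\label{lem:thin}
Let $\ell_0>0$ and $N\geq0$, and let $I\subset\{0<r<1\}$ be a compact segment of a
ray from the origin. There are a convex neighborhood $U$ of $I$ and an integer
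$k_0$ such that
\[
\ell K_1*G^0\succeq\ell a^{-n}K_a^q*G^1
\]
whenever $\ell\geq\ell_0$, $q\in I$, $1/a\in k_0\N$, and $G^\sigma\geq0$ is a family
of smooth Hamiltonians for which $\Phi_{G^0}\Phi_{G^\sigma}^{-1}$ is a product of
$N$ commutators in $U$.
\end{lem}

\begin{proof}
Choose $k_1\geq2$ with $(3N+4)/k_1\leq\ell_0$. After a unitary change of
coordinates, $I$ lies in $U=\{r<1,\ 0<\theta_1<1/k_1\}$. Let $k=1/a$ be a large
multiple of $k_1$.

Step 1. By (R2), replace $K_1$ by $A=K_{1+\epsilon,\kappa}$, with $\epsilon$ small
and $\kappa<\epsilon/2$. Its flow $R_t$ rotates $\{r<1+\epsilon/2\}$ by $t$ turns.
Let $U^+$ be the part of this ball where $0<\theta_1<1/k_1$. Remark
\ref{rem:planar} gives an embedding
\[
\varsigma_1:D(1/k)\to\{0<\theta_1<1/k\},\qquad
\mu_1\circ\varsigma_1\leq k\mu_1+\epsilon/4.
\]
Push $\max(1-k\mu_1-\mu_2-\dots-\mu_m,0)$ forward by
$\varsigma_1\times\mathrm{id}$. The result lies below a smooth function
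$T_0\leq A$ which is supported in $U^+\cap\{\theta_1<1/k\}$ and is independent of
$\theta_2,\dots,\theta_m$. Put $T_j=T_0\circ R_{-j/k}$ for $j\in\mathbb Z/k$, and
$T=\sum T_j\leq A$.

By \eqref{eq:split}, we may replace $\ell A$ by the concatenation of $\ell T$ with
a non-negative Hamiltonian generating $\Phi_T^{-t}R_t$, $0\leq t\leq\ell$. Cut the
latter at multiples of $1/k$. Since $R_{1/k}$ preserves $T$, a piece of duration
$\tau$ has time-one map $\Phi_T^{-\tau}R_\tau$. Keep one piece $J'$ with
$\tau=1/k$ and $P=3N+3$ pieces with $\tau=1/k_1$, and discard the rest. We now have
\[
\ell T*J'*J_1*\dots*J_P*G^0.
\]
The common time-one map $R$ of the $J_i$ displaces $U^+$.

Step 2. If $g=\Phi_{\sum y_jT_j}$, then
\[
g\,\Phi_{J'}\,g^{-1}=\Phi_{\sum(y_j-y_{j-1})T_j}\,\Phi_{J'}.
\]
Thus any change in the coefficients of the $T_j$ which preserves their sum can be
compensated by conjugating $J'$. By (R3), we may replace $\ell T$ by $k\ell T_0$,
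and then discard the conjugate of $J'$.

In the chart $\varsigma_1\times\mathrm{id}$, pass to
$k\ell\max(1-k\mu_1-\mu_2-\dots-\mu_m,0)$ by (R1). Repeat the construction for
$z_2,\dots,z_m$, keeping only the piece $J'$ each time. We reach
$\ell a^{-n}K_a$ in a chart $\varsigma_1\times\dots\times\varsigma_m$ which takes
$\{r\leq a\}$ into $U^+$.

Step 3. This chart is isotopic within $U^+$ to translation by $q$. Indeed, first
compose its factors with $(\mu,\theta)\mapsto(\mu/\tau,\tau\theta)$, for
$1\leq\tau\leq k/k_1$. For large $k$ their images then lie in
$\{\mu<1/(2m),\ 0<\theta<1/k_1\}$. There each factor is isotopic to a translation,
by Remark \ref{rem:planar}. Finally, translate within the convex set $U$.

Extend this isotopy to $g^\sigma\in\Ham_c(U^+)$. Smooth the cone, and let $\psi$ be
its time-one map. Conjugate the cone by $g^\sigma$ while deforming $G^0$ to
$G^\sigma$. The total time-one map stays constant if $R^P$ is replaced by $R^Pc$,
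where
\[
c=R^{-P}[g^\sigma,\psi^{-1}]R^P\cdot\Phi_{G^0}\Phi_{G^\sigma}^{-1}.
\]
Lemma \ref{lem:absorb} achieves this by conjugating the $J_i$. Apply (R3) and
discard them.
\end{proof}

Taking $G^\sigma=0$, we see that a cone of rational size may be replaced by a cone
of the same integral and of size $a$, centered at any prescribed interior point of
its support other than its center. It suffices that $1/a$ be sufficiently
divisible.

\begin{lem}\label{lem:gather}
Let $0<\ell<1/4$, and let $p_0,\dots,p_d$ be distinct points of $\{0<r<1/2\}$ with
$r(p_i)\neq r(p_0)$ for $i\geq1$. There is a $\delta>0$, and for each small $h$ an
integer $k_0$, with the following property. Let $O_i\subset O_0$ be balls centered
at $0$. Let $\iota_i$ be a symplectic embedding of $O_i$ which is isotopic to
translation by $p_i$ within the $\delta$-ball $B_i$ about $p_i$. Let $T_i\geq0$ be a
Hamiltonian on $O_i$ for $i\geq1$. Then
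\[
\ell'S^h*\iota_{1*}T_1*\dots*\iota_{d*}T_d\ \succeq\
\iota_{0*}\big(\ell''K_a^w*T_1*\dots*T_d\big)
\]
whenever $|\ell'-\ell|<\delta$, $1/a\in k_0\N$, and $K_a^w$ is supported in
$\Int O_0$. Here $\ell''$ makes the integrals of the two sides equal.
\end{lem}

\begin{proof}
Smooth all the factors. Let $R_t$ be the flow of the first, and let $\psi_i$ be the
time-one maps of the others. Put $\tau=1/(6d+12)$.

Choose $d+2$ arcs in $\{0<r<1/2\}$ along which $r$ is strictly monotone. For
$i\leq d$, the $i$th arc joins $p_i$ to $p_0$ and misses the other $p_j$. The last
two join an auxiliary point $p'$ to $p_0$ and to $R_{-1}p_0$. Rotation preserves
$r$. Therefore thin neighborhoods $U_i$ of the arcs satisfy
\begin{equation}\label{eq:arcs}
R_\tau U_i\cap U_i=\emptyset,\qquad
R_tU_i\cap B_0=\emptyset\quad(1/2\leq t\leq1-\tau),
\end{equation}
for small $\delta$ and all speeds near $\ell$. We may also assume that
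$\delta$-balls can be translated along the arcs within the $U_i$, and that
$U_i\cap B_j=\emptyset$ for distinct $i,j\in\{1,\dots,d\}$.

Choose an isotopy $g$ in $B_0$ taking translation by $p_0$ to $\iota_0$, and
isotopies $f_i$ in $U_i$ taking $\iota_i$ to $\iota_0|_{O_i}$. Put
$\psi=\psi_1\cdots\psi_d$ and $\psi^\sigma=\prod f_i\psi_if_i^{-1}$. Then
\[
\psi(\psi^\sigma)^{-1}=[\psi_d,f_d]\cdots[\psi_1,f_1].
\]
Inserting a translate of $g$ supported near $p'$ shows that
$(R_{-1}g^{-1}R_1)g$ is a product of two commutators, one in each of $U_{d+1}$ and
$U_{d+2}$. Hence
\[
c=R_{1/2}\,(R_{-1}g^{-1}R_1g)\,\big(g^{-1}\psi(\psi^\sigma)^{-1}g\big)\,R_{-1/2}
\]
is a product of $d+2$ commutators in the sets $R_{1/2}U_i$. It satisfies
\[
g\,(R_{1/2}c)\,R_{1/2}\,g^{-1}\,\psi^\sigma=R_1\psi.
\]

Apply Lemma \ref{lem:absorb} to $R_{1/2}c$, with $R=R_\tau$, and then apply (R3).
The $T_i$ are now in the chart $\iota_0$. The first factor has been cut into
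multiples of itself, in the charts $g\gamma_i$ and $g$. By \eqref{eq:arcs}, each
$\gamma_i$ is the identity on $B_0$. Split these pieces into cones of rational
size. In the chart of each, apply Lemma \ref{lem:thin} with $q=p_0+w$. Every cone
becomes a multiple of $\iota_{0*}K_a^w$, and we add them.
\end{proof}

The ends of a network will produce cones of arbitrarily small size. The next lemma
replaces them by a cone of fixed size.

\begin{lem}\label{lem:tail}
Let $b$ and $\lambda<1$ be positive rationals, and let $0<r(w^*)<b$. Let $w$ be a
small positive multiple of $w^*$, and let $a_0$ be rational and small compared with
$r(w)$. Put $K^{(j)}=K_{\lambda^ja_0}^{\lambda^{j/2}w}$. Given
$0<\ell_-<\ell_+$, there is an integer $k_0$ such that
\[
\ell K_b^{w^*}*\sum_{j=0}^{j_1}\ell_jK^{(j)}\succeq\ell'K_a
\]
for all $j_1$, all $\ell,\ell_j\in[\ell_-,\ell_+]$ and all $1/a\in k_0\N$. Here
$\ell'$ makes the integrals equal.
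\end{lem}

\begin{proof}
For $j_0<j_1$ we have
\begin{equation}\label{eq:tail}
\sum_{j>j_0}\ell_jK^{(j)}=c_{j_0}K^{(j_0)}
-\sum_{j\geq j_0}c_j\big(K^{(j)}-\lambda^{-n}K^{(j+1)}\big),
\end{equation}
where the numbers $c_j=\sum_{j<i\leq j_1}\ell_i\lambda^{n(i-j)}$ are uniformly
bounded. By (R2), smooth all the $K^{(j)}$ at the same relative scale $\kappa$.

Let $U_0$ be a thin connected neighborhood of the doubled supports of $K^{(0)}$ and
$K^{(1)}$ and of the segment between them. The function
$K^{(0)}-\lambda^{-n}K^{(1)}$ has mean zero. It is a commuting sum of two functions
as in Lemma \ref{lem:kinks}(2) and a bounded multiple of a fixed smooth function of
mean zero. By that lemma and Lemma \ref{lem:fine}, its flow for a bounded time is a
bounded product of commutators in $U_0$. The sets $\lambda^{j/2}U_0$ are disjoint
for even $j$, and also for odd $j$. So the flow of the last sum in
\eqref{eq:tail}, in either direction, is a product of $N$ commutators in
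$\bigcup_{j\geq j_0}\lambda^{j/2}U_0$. The number $N$ is independent of $j_0$,
$j_1$ and $\kappa$.

Split $\ell K_b^{w^*}$ into two equal factors, and let $I$ be the segment from $0$
to $2w$. Lemma \ref{lem:thin} provides a neighborhood $U$ of $I$ for this $N$.
Choose $j_0$ so that the union above lies in $U$. Applying the lemma to the second
factor, with $q=0$, removes all terms with $j>j_0$, if there are any, and increases
the coefficient of $K^{(j_0)}$.

At most $j_0+1$ terms remain. Replace each by a cone of size $a$ centered on $I$.
Translating these to $0$ changes the time-one map by at most $j_0+1$ commutators
near $I$. A last application of Lemma \ref{lem:thin}, to the first factor, leaves
only multiples of $K_a$.
\end{proof}

\section{Filling a Domain}\label{sec:filling}

In this section we prove Theorem \ref{thm:filling}.

\subsection{Constructing the Network}

Call two bumps adjacent if their active sets contain linked points. A periodic
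family of bumps is \emph{connected} if the resulting graph is connected and each end
carries a periodic walk through all but finitely many of its bumps.

\begin{prop}\label{prop:network}
There is a realized periodic network of volume $\Vol W$, with smooth Hamiltonians,
which is covered by a connected set of gates. The image of the center of $O_o$ is
linked to the active set of a gate. In the realizing families, the Hamiltonians are
supported in fixed compact subsets of the $\Int C_v$, and those of the gates do not
depend on $\eta$.
\end{prop}

\begin{proof}
We divide the proof into five steps.

Step 1: concentrating the volume. Choose a vector field $V$ near $W$ which points
inward along the smooth boundary and equals $\partial_s$ in the port. Near each
singular point, let it be the gradient of the defining quadratic form. We may assume
that its zero set $\Sigma$ in $W$ is finite, and that $V$ is linear in a Darboux
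chart about each zero. In these charts, $\Delta(z)=z/2$ preserves $V$ and $W$. The
connected manifold $W^*=W\setminus\Sigma$ is compact modulo $\Delta$. We make all
choices periodically, so that each step involves only finitely many.

Take a partition of unity $\chi_i$ on $W^*$, subordinate to flow boxes with
coordinates $(y,\tau)$ in which $V=\partial_\tau$. After refining it in the
variable $y$, we can find pairwise disjoint boxes $D_i\times I_i\subset\Int W$ in
these flow boxes such that $g_i(y)=\int\chi_i\,d\tau$ is supported in $\Int D_i$.
Indeed, an orbit meets the transversal discs already chosen in a discrete set, so
small new discs can be placed at distinct free values of $\tau$. We then thicken
the discs.

Let $\zeta_i\geq0$ have integral one and support in $\Int I_i$, and put
$\rho=\sum g_i\zeta_i$. Integrating each $g_i\zeta_i-\chi_i$ in $\tau$ and summing
gives a bounded periodic function $u$ with
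\[
Vu=\rho-1,\qquad u|_{\partial W}=0.
\]
Since $u$ is bounded, every forward orbit meets $\{\rho>0\}$.

Let $\Psi_\eta$ move each point $z$ along $V$ for time $(1-\eta)u(z)$. Its
derivative along an orbit is $\eta+(1-\eta)\rho$. So for $0<\eta<1$ it is a
diffeomorphism of $W^*$ fixing the boundary. Put $\Omega_\eta=\Psi_\eta^*\omega$.
The form $\Omega_0$ is symplectic where $\rho>0$. Elsewhere it has rank $2m$, and
$V$ lies in its kernel. By dominated convergence, its total volume is $\Vol W$.

Step 2: the vertices. The restrictions of $\Omega_0$ to the levels
$D_i\times\{\tau\}$ are pulled back from a compact family of hypersurfaces
transverse to $V$. Choose a fine partition of unity $\beta_k$ on $D_i$, and write
$g_i$ as $l$ consecutive copies of the sum $\sum_k\beta_kg_i/l$. Call the summands
$g_v$. Assign them, in order, disjoint intervals $I_v\subset I_i$, and replace
$g_i\zeta_i$ by $\sum g_v\zeta_v$. This changes $u$ only in $D_i\times I_i$.

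For large $l$, the $g_v$ are $C^\infty$-small and the new levels are
$C^\infty$-close to the old family. Thus $g_v$ is supported inside a ball
$D_v=\{t^2+|x|^2\leq\varrho_v^2\}\subset D_i$, in coordinates where
$\Omega_0=\omega_0$ on the bottom face of the box $D_v\times I_v$. Moreover, the map
\[
\Big(t\big/\sqrt{\varrho_v^2-|x|^2},\ \tau\Big)
\]
fibers the part $|x|<\varrho_v$ of this box over $Q_v=[-1,1]\times I_v$, with
$\Omega_0$-symplectic fibers. The induced connection is trivial near
$|x|=\varrho_v$. Its curvature is non-zero exactly where $\rho>0$.

The \emph{label} of a point in the top or bottom face is the value of $x$ at which
its characteristic enters $D_v$. Let $\cP_v$ be the projection of $\{g_v>0\}$ to
$\C^m$. If $x\notin\cP_v$, then $g_v$ and $dg_v$ vanish on the segment of $D_v$
over $x$, which is therefore a characteristic of every level. An orbit of $V$ which
enters the box with such a label leaves with the same label. An orbit which enters
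with a label in $\cP_v$ leaves with a label in the same component of $\cP_v$. Fix a
closed ball $C_v\subset\{|x|<\varrho_v\}$ whose interior contains
$\overline{\cP_v}$.

Step 3: the edges. A \emph{passage} is an orbit segment which runs from the interior
of a top face to the interior of a bottom face and meets no box in between. Near it,
$\Omega_0$ is pulled back from either face. Take a small disc in the fiber through
its initial point. Move this disc along $V$, sliding it along characteristics so that
it arrives in a fiber of the second box. It sweeps out a ribbon, whose attaching maps
are given by the labels.

Follow a short characteristic arc in a top face forward along $V$. It remains
characteristic until it enters a box with a label in some $\cP_{v'}$, and this must
happen because every orbit meets $\{\rho>0\}$. A characteristic segment meets
$\partial D_{v'}$ in at most two points. After shrinking the arc finitely many
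times, its orbits therefore avoid the sides of the boxes on the way. Hence every
label is joined to a point of some $\cP_{v'}$ by a sequence of passages. By
compactness, finitely many flow boxes of passages modulo $\Delta$ serve all points
of all $C_v$, provided that we choose ribbons meeting each of their characteristics
in an interior point.

To choose these ribbons disjointly, take an $\epsilon$-net of bounded multiplicity
in a transversal of each flow box. Place one point on each corresponding
characteristic segment, at distance at least $C\epsilon$ from those already placed,
where $C$ is a large constant. This is possible for small $\epsilon$. Only boundedly
many earlier points lie within $C\epsilon$ of the segment, and each excludes a length
$O(\epsilon)$. The ribbons of radius $2\epsilon$ about these passages are disjoint,
and we may assume that they end in distinct fibers. By compactness again, every point
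of every $C_v$ is linked to a periodic family of compact subsets of the $\cP_{v'}$.
These meet finitely many components modulo $\Delta$.

We next connect these components. Call two components equivalent if a sequence of
passages joins labels in them, and take the transitive closure. Each point of
$\{\rho>0\}$ determines a component. Repeating the argument with short arcs shows
that two such points on one orbit determine equivalent components. The class met by
the forward orbit is thus a locally constant function on $W^*$, so there is only one
class. The same argument applies in the model of an end, with the periodic data
extended to all scales. This model is $\C^n\setminus0$ or the punctured cone, and it
is connected because $n\geq2$. So finitely many further passages modulo $\Delta$
connect all the components in use, and join those of an end to one another and to
their translates within that end. Slide these passages along characteristics to miss
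the previous ribbons, and add thin ribbons about them.

The root is obtained in the same way from the characteristic $\{s=0,\,x=0\}$ of the
port. We make it equal to $\{t=0\}\times O_o$ near $\partial W$. If an edge is a loop,
insert a vertex with zero Hamiltonian. Finally, choose balls
$X_v\subset\{|x|<\varrho_v\}$ which contain $C_v$ and the images of the attaching
maps in their interiors.

Step 4: the embeddings. Choose a rectangle $[-1,1]\times[0,1]$ inside $Q_v$, with new
coordinates $(t,\tau)$, so that the support of $\rho$ lies over $(0,1)^2$. Continue
the ribbons to distinct points of its bottom side with $t<0$, arriving vertically.
We do this along disjoint arcs outside the rectangle, going around the side on which
labels were defined.

Take Darboux coordinates for $\Omega_\eta$ on one fiber over the bottom side,
depending smoothly on $\eta$ and equal to the labels for $\eta=0$. Extend them by
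parallel transport, first along that side and then vertically. In these coordinates
\[
\Omega_\eta=\omega_0+dt\wedge da_\eta,\qquad a_\eta|_{\tau=0}=0.
\]
With the right orientation of the rectangle, $\partial_\tau a_\eta>0$ for $\eta>0$.
So $s=a_\eta$ completes $(t,x)$ to a Darboux chart.

Put $H_v=a_0|_{\tau=1}$. This is a non-negative Hamiltonian whose integral is the
$\Omega_0$-volume of the box. Also, $H_v(\cdot,x)$ vanishes identically exactly when
$x$ lies on a horizontal section along which the curvature vanishes, that is, when
$x\notin\cP_v$. Let $0\leq\chi\leq1$ be supported in $(0,1)\times\Int C_v$ and equal
to one on the support of $H_v$. If $H_v=0$, take $\chi=0$. The cell of
$\chi\,a_\eta|_{\tau=1}$ lies over the rectangle.

For small $\eta$, the characteristics of $\Omega_\eta$ still run along the ribbons,
after a slight shrinking of the $O_e$. They define attaching maps which are smooth in
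$\eta$. The map $\Psi_\eta$ fixes $\partial W$ and preserves the root ribbon near it.
Applying $\Psi_\eta$ and Remark \ref{rem:reroute}, we see that the network is
realized.

Step 5: the gates. In each component in use, choose a compact connected set which
contains the compact sets and the endpoints of chains found in Step 3. Cover it by
the active sets of finitely many small bumps, each supported where $H_v>0$ during
some time interval. If their coefficients are small, \eqref{eq:split} splits them off
one after another, for all small $\eta$. Give each its own vertex by Remark
\ref{rem:reroute}(a). These gates cover the network and are connected.
\end{proof}

\subsection{Proof of the Filling Theorem}

\begin{proof}[Proof of Theorem \ref{thm:filling}]
The choices in Steps 1 and 2 are made once, before the amount of unfilled volume is
specified.

Step 1. Take the network of Proposition \ref{prop:network}. Halve each gate, to
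obtain two connected covering sets $\cG$ and $\cG'$. At the other vertices with
non-zero Hamiltonian, apply Lemma \ref{lem:bumps}. Absorb the errors in $\cG$ by
Proposition \ref{prop:correction}. We take $\beta$ so small that $\cG'$ still covers,
is still connected, and is still linked to the center of the root.

The construction is periodic, has bounded range, and is smooth in $\eta$. We
therefore obtain a periodic network $\cN$ of volume $\Vol W$ whose Hamiltonians are
concatenations of bumps. It is realized by networks of the same kind, in which the
coefficients, charts and attaching maps vary smoothly with $\eta$. Every bump is
adjacent to a gate of $\cG'$, so the family of all bumps is connected.

Step 2. Let $N$ be $N_2$ times the largest number of bumps at a vertex. Let $P$ be
given by Proposition \ref{prop:correction} for $\cG'$, and regard each gate of $\cG'$
as $P$ equal bumps. Split the bumps further into equal parts, one for each visit of
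the periodic walks, so that these walks become disjoint simple rays. Extend the rays
to a spanning tree of bumps. Its root is a bump whose active set is linked to the
center of $O_o$, and we may assume that it has other nodes. Give depth $0$ to a finite
subtree containing the root and all branch points. Give depth $j\geq1$ to the $j$th
remaining period of each ray.

Represent the edges of the tree, and its link to the port, by chains without repeated
points. We perturb these chains, except the one from the port, one at a time modulo a
high power of $\Delta$. In this way we arrange that they have no common points, and
that at each bump the incoming endpoints $p_1,\dots,p_d$ and the outgoing endpoint
$p_0$ satisfy $r(p_i)\neq r(p_0)$. Up to scaling there are finitely many such
configurations, so one $\delta$ serves for all of them in Lemma \ref{lem:gather}.

Thicken the chain leaving a bump of depth $j$, using the ball of radius
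$\lambda^{j/2}\epsilon$ as its cross-section. For small $\epsilon$, the
cross-sections are disjoint. Their embeddings are also isotopic to translations as
Lemma \ref{lem:gather} requires, by linearization and the connectedness of the
symplectic group. Choose $\beta$ so that both properties persist when the charts and
attaching maps are moved by $2\beta$-small isotopies. Let $\alpha$ be given by
Proposition \ref{prop:correction}, and fix a sufficiently small $h$.

Lemma \ref{lem:gather} now determines the permitted sizes of cones. For the root,
choose a permitted cone $K_b^{w^*}$ with $0<r(w^*)<b$. Then choose $w$ and $a_0$ as
in Lemma \ref{lem:tail}, with $K^{(j)}$ permitted at every other bump of depth $j$.

Step 3. Let $j_1$ be large and let $\vartheta<1$ be close to $1$. Take $\cN_\eta$
realizing a subnetwork which extends well beyond depth $j_1$. In its own rescaled
chart, deform each bump $\ell S$ linearly to $\ell cS^{h,\kappa}$. The error at a
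vertex is a product of the flows in Lemma \ref{lem:kinks}(1), conjugated by the
charts and by the undeformed flows of the other bumps. For small $\eta$, these maps
are uniformly Lipschitz, independently of $h$. So the errors are $\alpha$-fine if $h$
was chosen small enough, and Proposition \ref{prop:correction} applies.

Take $\eta$ and $\kappa$ small, and use (R1) and Remark \ref{rem:reroute}(b). We find
that the tree, truncated at depth $j_1$, embeds. Each of its vertices carries a
multiple of $S^h$ whose integral is $\vartheta$ times that of the original bump, and
its attaching maps satisfy the hypotheses of Lemma \ref{lem:gather}.

Step 4. We work from the leaves to the root. At a leaf, Lemma \ref{lem:gather} gives a
Hamiltonian $\iota_{0*}T$ in the outgoing cross-section. Away from the root, $T$ is a
sum of multiples of the $K^{(j)}$, whose supports are disjoint. Smooth $T$ and apply
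Proposition \ref{prop:moser} with $\Theta_e^\sigma=\Phi_T^{\sigma}$, for the
appropriate orientation of $e$. This replaces $T$ by $(1-\sigma)T$ at the leaf, and
appends $\sigma T$ on the right at the next vertex. The other attaching maps do not
change, since their images miss that of $e$. Delete the leaf and continue.

In the end, the root carries, in the coordinates of the port, a Hamiltonian
\[
\ell K_b^{w^*}*\sum_{j\leq j_1}\ell_jK^{(j)}.
\]
If there are no ends, only $j=0$ occurs. By periodicity, the coefficients lie between
positive bounds independent of $j_1$ and $\vartheta$. Lemma \ref{lem:tail} gives an
integer $k_0$, also independent of $j_1$ and $\vartheta$, such that this Hamiltonian
may be replaced by $\ell'K_a$ whenever $1/a\in k_0\N$. The integral of $\ell'K_a$
tends to $\Vol W$ as $j_1\to\infty$ and $\vartheta\to1$.

Over a point $x$, the remaining cell and ribbon consist of a fixed planar tree and a
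region of area $\ell'K_a(x)$, and these regions are nested. Apply the half-disc case of
Remark \ref{rem:planar} to thin neighborhoods of finitely many of these sets, with
closely spaced areas. The product of the resulting map with the identity of $\C^m$
embeds the half-ellipsoid
\[
\{s\geq0,\ r\leq a,\ \mu_0/2\leq\ell'K_a(x)\}
\]
in the required way. Thus $1/(k_0k)$ is admissible for every $k\in\N$.

Step 5. The admissible numbers form a closed subset of $(0,\infty)$, because
$\vartheta E_a^+\subset\vartheta'E_{a'}^+$ when $\vartheta<\vartheta'$ and $a'$ is
near $a$. Hence the sets
\[
\mathcal A_l=\{c>0\ :\ c/(lk)\text{ is admissible for all }k\in\N\}
\]
are closed. Applying Steps 1--4 to $(W,\omega/c)$ shows that they cover $(0,\infty)$.
By Baire's theorem, some $\mathcal A_l$ contains an open interval $I$. The intervals
$I/(lk)$ overlap for consecutive large $k$, so every sufficiently small $a$ is
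admissible.
\end{proof}

\section{Applications to Relative and Real Packing}\label{sec:applications}

Let $M$ and $L$ be as in Theorem \ref{thm:balls}. If $M$ has boundary, we regard it as
a subset of a slightly larger open symplectic manifold.

\begin{lem}\label{lem:wall}
The manifold $M$ is the union of two domains $W_\pm$ of equal volume, with disjoint
interiors and $L\subset\partial W_+\cap\partial W_-$. In some Darboux chart, $L=\R^n$
and $W_\pm=\{\pm s\geq0\}$. In the real case, $\phi(W_+)=W_-$, and $\phi$ is complex
conjugation in this chart.
\end{lem}

\begin{proof}
Identify a neighborhood of $L$ with a neighborhood of the zero section in $T^*L$. In
the real case we may assume that $\phi(q,p)=(q,-p)$; see \cite{Me}. Choose a vector
field $\xi$ on $L$ with finitely many zeros, equal to $\sum\pm q_j\partial_{q_j}$ near
each of them. Put $f=p(\xi)$ near $L$. Its only critical points are the zeros of $\xi$,
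where $f=\sum\pm q_jp_j$. Near any other point of $L$, we may take
$\xi=\partial_{q_0}$ and $z_j=q_j+ip_j$. Then $f=s$, which gives the required chart.

Extend $f$ to $M$ so that it is transverse to zero away from $L$ and does not vanish on
$\partial M$. In the real case, extend it as a generic section of the sign line bundle
over $(M\setminus L)/\phi$, so that $f\circ\phi=-f$. Put $W_\pm=\{\pm f\geq0\}$.

Since $n\geq2$, the set $M\setminus L$ is connected. If $\Int W_+$ is disconnected, an
arc in $W_-\setminus L$ therefore joins two of its finitely many components. Transfer a
thin tube about this arc to $W_+$, and round the corners. This does not disconnect any
component of $\Int W_-$, since $\dim M\geq4$. In the real case, take the arc disjoint
from its mirror image, and transfer the mirror tube to $W_-$. Repeating this, on both
sides, makes both interiors connected.

In the real case the volumes are equal. Otherwise, choose a volume form which agrees
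with $\omega^n/n!$ outside a compact subset of $\Int M\setminus L$ and gives each half
the mass $\frac12\Vol M$. Moser's theorem for volume forms provides a diffeomorphism,
compactly supported in $\Int M\setminus L$, which moves the halves to domains of equal
volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ellipsoid}]
Since the volume is fixed, $a\to0$ as $b/a\to\infty$. Apply Theorem \ref{thm:filling}
to $W_+$ with the port $(z_0,x)$, and to $W_-$ with the port $(-z_0,x)$, using the same
$a$, $\vartheta$ and $\delta$. We obtain embeddings of the upper and lower halves of
$\vartheta E(b,a)$. Both equal $(\delta t,s/\delta,x)$ near $\{s=0\}$, so they form one
symplectic embedding $\psi$. Points with $s\neq0$ are sent into $\Int W_\pm$, and so
miss $L$. A point with $s=0$ is sent into $L$ exactly when $x\in\R^m$. Hence $\psi$ is
relative.

In the real case, define $\psi$ on the lower half by $\psi(z)=\phi(\psi(\bar z))$. This
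has the same formula near $\{s=0\}$, and the resulting embedding is real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balls}]
By Theorem \ref{thm:ellipsoid} with $b/a=k$, it suffices to pack $E(k,1)$ fully by $k$
equal real balls. Fix $\epsilon>0$. Cut $D(k)$ along $k-1$ disjoint arcs which are
invariant under conjugation, and which agree outside a tiny disc with the rays at
angles $\pm\pi j/k$, $1\leq j<k$. For $\epsilon/2\leq c\leq1$, each of the $k$ pieces
meets $D(kc)$ in a symmetric topological disc whose area is arbitrarily close to $c$.

Apply Remark \ref{rem:planar} to the upper halves, and reflect. This gives $k$ disjoint
area-preserving embeddings $\varsigma_j:D(1-\epsilon)\to D(k)$ which commute with
conjugation and satisfy $\mu_0\circ\varsigma_j\leq k(\mu_0+\epsilon)$. The maps
$\varsigma_j\times\mathrm{id}$ are then disjoint real embeddings of the ball
$E(1-\epsilon,1-\epsilon)$ in $E(k,1)$. They fill the fraction $(1-\epsilon)^n$ of its
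volume, and $\epsilon$ was arbitrary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} A. Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui
pr\'eservent une forme symplectique}, Comment. Math. Helv. \textbf{53} (1978), 174--227.

\bibitem{BaC} J.-F. Barraud and O. Cornea, \emph{Lagrangian intersections and the Serre
spectral sequence}, Ann. of Math. \textbf{166} (2007), 657--722.

\bibitem{Bi1} P. Biran, \emph{Symplectic packing in dimension 4}, Geom. Funct. Anal.
\textbf{7} (1997), 420--437.

\bibitem{Bi2} P. Biran, \emph{A stability property of symplectic packing}, Invent. Math.
\textbf{136} (1999), 123--155.

\bibitem{BiC} P. Biran and O. Cornea, \emph{Rigidity and uniruling for Lagrangian
submanifolds}, Geom. Topol. \textbf{13} (2009), 2881--2989.

\bibitem{Bu} L. Buhovsky, \emph{A maximal relative symplectic packing construction},
J. Symplectic Geom. \textbf{8} (2010), 67--72.

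\bibitem{BIP} D. Burago, S. Ivanov and L. Polterovich, \emph{Conjugation-invariant norms
on groups of geometric origin}, Adv. Stud. Pure Math. \textbf{52} (2008), 221--250.

\bibitem{BH} O. Buse and R. Hind, \emph{Ellipsoid embeddings and symplectic packing
stability}, Compos. Math. \textbf{149} (2013), 889--902.

\bibitem{BHO} O. Buse, R. Hind and E. Opshtein, \emph{Packing stability for symplectic
4-manifolds}, Trans. Amer. Math. Soc. \textbf{368} (2016), 8209--8222.

\bibitem{CGH} D. Cristofaro-Gardiner and R. Hind, \emph{Boundaries of open symplectic
manifolds and the failure of packing stability}, arXiv:2307.01140.

\bibitem{E1} O. Edtmair, \emph{Packing stability and the subleading asymptotics of
symplectic Weyl laws}, arXiv:2509.15390.

\bibitem{E2} O. Edtmair, \emph{Smooth perfectness of Hamiltonian diffeomorphism groups},
arXiv:2509.16327.

\bibitem{MP} D. McDuff and L. Polterovich, \emph{Symplectic packings and algebraic
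geometry}, Invent. Math. \textbf{115} (1994), 405--434.

\bibitem{MS} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology},
second ed., Oxford University Press, 1998.

\bibitem{Me} K. R. Meyer, \emph{Hamiltonian systems with a discrete symmetry},
J. Differential Equations \textbf{41} (1981), 228--238.

\bibitem{O1} OpenAI, \emph{Symplectic ball packings in higher dimensions}, preprint,
September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Maximal multipoint Seshadri constants in higher dimensions},
preprint, October 2026, github.com/openai/math.

\bibitem{Po} L. Polterovich, \emph{The geometry of the group of symplectic
diffeomorphisms}, Birkh\"auser, 2001.

\bibitem{Ri} A. Rieser, \emph{Lagrangian blow-ups, blow-downs, and applications to real
packing}, arXiv:1012.1034.

\bibitem{S1} F. Schlenk, \emph{Embedding problems in symplectic geometry}, de Gruyter,
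2005.

\bibitem{S2} F. Schlenk, \emph{Symplectic embedding problems, old and new}, Bull. Amer.
Math. Soc. \textbf{55} (2018), 139--182.

\bibitem{Tr} L. Traynor, \emph{Symplectic packing constructions}, J. Differential Geom.
\textbf{41} (1995), 735--751.

\end{thebibliography}
\end{document}
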